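\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\DeclareMathOperator*{\res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pt}{\widetilde{\mathbb{P}}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Relaxation to equilibrium of soliton gases of the focusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We consider the Focusing Nonlinear Schr\"odinger (FNLS) equation on the line, started from an infinite train of independent random multi-soliton pulses of any density below condensation. Only the point spectrum is random; the positions and phases may be fully coherent. We prove that as $t\to\infty$ the wave field converges in law, without time averaging, to a stationary and mixing random solution that depends only on the density of states. This equilibrium soliton gas is explicit: its spectral data form a Poisson process conditioned to minimize a Coulomb energy. For slowly modulated trains we prove that local equilibrium holds at every macroscopic point with nonzero time, the local density of states being transported by the kinetic equation. Finally we show that soliton shielding is absent at equilibrium. A single sample determines the whole two-dimensional density of states, so the local conservation laws do not determine the final state.
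\end{abstract}

\maketitle

\noindent{\bf Introduction.}
The statistical theory of integrable waves \cite{Z71,Z09,EK,ET,BDE,review} rests on two postulates. The first is {\it relaxation}: a homogeneous random ensemble of solitons forgets how it was prepared and settles into a stationary state determined by its density of states. The second is {\it local equilibrium}: a slowly varying ensemble looks, near each point, like one of these stationary states. For the FNLS equation
\begin{equation}\label{FNLS}
i\psi_t+\tfrac12\psi_{xx}+|\psi|^2\psi=0
\end{equation}
relaxation was observed numerically in \cite{GA}.

Statements of this kind are classical for free particles and hard rods \cite{Dob,BDS}. More recently, hydrodynamics was derived for the box-ball system \cite{CS}, and effective velocities for the Toda lattice in thermal equilibrium \cite{Agg}. For wave equations, deterministic gases were analyzed in \cite{GGJM,GGJMM}, and Doyon \cite{Doyon} located the individual solitons in a Korteweg--de Vries gas. Bertola, Grava and Orsatti \cite{BGO} introduced FNLS gases whose spectrum, deterministic or random, fills a planar domain. They discovered {\it soliton shielding}: a gas that fills a disk can produce the field of one soliton. A law of large numbers and a central limit theorem for random gases of this type were proved in \cite{GGMN}. These results concern bounded $(x,t)$, where the limit is deterministic. To our knowledge, neither postulate has been proved for the FNLS equation. Here we prove both for a large class of soliton gases, and identify the limiting random field.

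We use the Riemann--Hilbert problem (RHP) for pure solitons \cite{FT}. Given finitely many poles $w_j$ and constants $\alpha_j\ne0$, let $Y(z)=\mathbb I+\mathcal O(1/z)$ be the rational $2\times2$ matrix with simple poles at $w_j,\bar w_j$ and
\begin{equation}\label{RHP}
\res_{w_j}Y=\lim_{z\to w_j}Y\begin{pmatrix}0&0\\ \alpha_je^{2\theta}&0\end{pmatrix},\qquad
\res_{\bar w_j}Y=\lim_{z\to\bar w_j}Y\begin{pmatrix}0&-\bar\alpha_je^{-2\theta}\\0&0\end{pmatrix},
\end{equation}
where $\theta=i(zx+z^2t)$. When all $w_j\in\C^+$, the function $\psi=2i\lim_{z\to\infty}zY_{12}$ is the multi-soliton with eigenvalues $w_j$ and norming constants $\alpha_j$. Convergence of fields always means convergence in $C^\infty(\R^2)$, that is, locally uniformly with all derivatives.

Fix a compact set $\D\subset\C^+$ bounded by finitely many piecewise smooth curves. Put
\[
\Lambda(z,w)=\log\frac{z-\bar w}{z-w},\qquad G=\re\Lambda,\qquad (Gf)(z)=\int_\D G(z,w)f(w)\,d^2w .
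\]
A Lipschitz function $f\ge0$ on $\D$ is a {\it subcritical} density of states if
\[
\gamma_f(z):=\im z-(Gf)(z)>0\quad\text{on }\D .
\]
In the theory of \cite{ET} every gas has $\gamma_f\geq0$, and equality defines a condensate. The effective velocity $v_f$ and the kinetic equation \cite{EK} are given by
\begin{equation}\label{kin}
\gamma_fv_f+G(fv_f)=-\im z^2,\qquad \partial_Tf+\partial_X(v_ff)=0 .
\end{equation}

{\it The initial data.} Fix $n\ge1$ and a spacing $\ell>0$, and let $L$ be a large modulation scale. At each site $m\ell$, $m\in\mathbb Z$, we place an $n$-soliton pulse. We write $m_j$ for the pulse that contains soliton $j$. Our assumptions are the following.
\begin{itemize}
\item The pulses are independent. The eigenvalues of pulse $m$ have joint density $p(\cdot\,;m\ell/L)$ on $\D^n$. The function $p(\cdot\,;s)$ is Lipschitz on $\D^n\times\R$, and is constant in $s$ near $+\infty$ and near $-\infty$.
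\item The density of states $\rho(\cdot,s)$, defined as $\ell^{-1}$ times the sum of the $n$ marginals of $p(\cdot\,;s)$, is subcritical for every $s$.
\item The norming constants $c_j$ are arbitrary functions of the eigenvalues of their own pulse, uniformly Lipschitz and uniformly bounded away from $0$ and $\infty$.
\end{itemize}
The nonlinear superposition of the pulses with $|m|\le K$ is the multi-soliton with eigenvalues $z_j$ and norming constants
\begin{equation}\label{train}
c_j\,e^{-2iz_jm_j\ell}\prod_{k:\,m_j<m_k\le K}\Big(\frac{z_j-\bar z_k}{z_j-z_k}\Big)^2 .
\end{equation}
The product cancels the shifts caused by the other pulses, so that for large $\ell$ each pulse has its prescribed shape and place at $t=0$. As $K\to\infty$ these solutions converge almost surely to a smooth solution $\psi$, the {\it pulse train}. For example, the train can be a lattice of solitons in phase whose eigenvalues have an arbitrarily small random spread. Each pulse can also be one of the uniformly distributed clusters of \cite{BGO}.

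{\it The equilibrium state.} A {\it configuration} is a family of triples $(z_j,\sigma_j,\zeta_j)$, with distinct $z_j\in\D$, signs $\sigma_j=\pm1$ and $\zeta_j\in\C/2\pi i\mathbb Z$. Its field is defined by \eqref{RHP} with
\[
(w_j,\alpha_j)=\big(z_j,\,2\im z_j\,e^{-\zeta_j}\big)\ \text{ if }\sigma_j=1,\qquad
(w_j,\alpha_j)=\big(\bar z_j,\,2\im z_j\,e^{\bar\zeta_j}\big)\ \text{ if }\sigma_j=-1 .
\]
Infinite families are treated in Lemma 1. The sign records whether the soliton is counted to the left ($+$) or to the right ($-$) of the observer. Put $h_j=\re\zeta_j$ and $E_j=\sigma_jh_j$, and for a finite set $I$ of indices let
\begin{equation}\label{energy}
\E(I)=\sum_{j\in I}E_j+\sum_{j,k\in I,\ j\ne k}\sigma_j\sigma_kG(z_j,z_k).
\end{equation}
The configuration is a {\it ground state} if $\E(I)\ge0$ for all $I$. For subcritical $f$, let $\Pi_f$ be the Poisson process of points $(z_j,\zeta_j)$ with intensity
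\[
V(z)\,d^2z\,\frac{d^2\zeta}{2\pi},\qquad V=\frac f{2\gamma_f},
\]
and with signs $\sigma_j=\sgn h_j$. We will see that it is a ground state with positive probability. The {\it equilibrium soliton gas} $\nu_f$ is the law of its field conditioned on that event.

\head{Theorem 1 (relaxation).} {\it If $p$ does not depend on $s$, then the law of $\psi(\cdot\,,t+\cdot)$ converges to $\nu_\rho$ as $t\to\pm\infty$.}

\head{Theorem 2 (local equilibrium).} {\it The profile $\rho$ determines, through \eqref{U} below, a continuous subcritical weak solution $f(z;X,T)$ of \eqref{kin} with $f(z;X,0)=\rho(z,X)$. For every $X\in\R$ and every $T\ne0$, the law of $\psi(LX+\cdot\,,LT+\cdot)$ converges to $\nu_{f(\cdot\,;X,T)}$ as $L\to\infty$.}

\head{Theorem 3 (mixing and absence of shielding).} {\it The measure $\nu_f$ is invariant and mixing under the translations of the $(x,t)$ plane. Almost every sample determines $f$, so different densities give mutually singular measures.}

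\medskip
Two trains with the same $\rho$ therefore have the same limit, whatever their phases, pulse shapes and internal correlations. On the other hand, take independent eigenvalues uniformly distributed in a disk with center $\lambda_0$, and $\ell$ large. The local conserved quantities of a pulse are multiples of $\sum_j\im z_j^k$. Their means $n\im\lambda_0^k$ do not depend on the radius, by the mean value property that also causes shielding. Yet by Theorems 1 and 3, different radii lead to mutually singular final states.

The difficulty in the proofs is that each soliton undergoes of order $t$ collisions. Which solitons are near the observer is then decided by a self-consistent problem with fluctuations of size $\sqrt t$, while the field depends on their positions to precision $o(1)$. We do not solve this problem. We condition on its solution, namely on the signs of the ground state, and resample the fine digits of the eigenvalues. Under this conditioning the relevant solitons are independent, up to an event whose probability stays bounded below.

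\head{Deterministic soliton gas.}
Below, $C$ and $c$ denote positive constants independent of $L$. A configuration is {\it admissible} if $\#\{j:E_j\le u\}=\mathcal O(u)$ as $u\to\infty$ and, for some $M\geq 0$,
\begin{equation}\label{sep}
G(z_j,z_k)\le M+\sqrt{|E_j|}+\sqrt{|E_k|}\qquad(j\ne k).
\end{equation}
It is {\it $M$-tame} if moreover $E_j\ge-1$ for all $j$ and $\sum_j(2+E_j)^{-2}\le M$. We say that configurations converge if, for arbitrarily large $u$, their finitely many triples with $E_j\le u$ converge.

We need the following uniqueness theorem, which goes back to Beurling; the sharp form is in \cite{Sib}.
\begin{itemize}
\item[(B)] {\it Let $w_k$ be a bounded sequence of distinct points and let $|a_k|\le Ce^{-ck}$. If $\sum_ka_k/(z-w_k)=0$ for all large $|z|$, then every $a_k$ is zero.}
\end{itemize}

\head{Lemma 1.} {\it The fields of the finite truncations of an admissible configuration converge to a smooth solution of \eqref{FNLS}. This field is unchanged by the flip of an index $k$,
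\begin{equation}\label{flip}
\zeta_j\mapsto\zeta_j+2\sigma_k\Lambda(z_j,z_k)\ \ (j\ne k),\qquad \zeta_k\mapsto\zeta_k,\qquad\sigma_k\mapsto-\sigma_k .
\end{equation}
Moving the origin to $(x,t)$ replaces $\zeta_j$ by $\zeta_j-2i(z_jx+z_j^2t)$. If $M$-tame configurations, with $M$ fixed, converge to an admissible one, then their fields converge.}

\noindent{\it Proof.} Let $\tau_j=\sqrt{\alpha_j}\,e^{\theta(w_j)}$ and $A_{jk}=\tau_j\bar\tau_k/(w_j-\bar w_k)$. For a finite configuration the columns of $Y$ are
\[
Y_1=\binom10+\sum_j\frac{\tau_j}{z-w_j}\binom{\xi_j}{\eta_j},\qquad
Y_2=\binom01+\sum_j\frac{\bar\tau_j}{z-\bar w_j}\binom{-\bar\eta_j}{\bar\xi_j},
\]
and \eqref{RHP} becomes
\begin{equation}\label{lin}
\xi=-A\bar\eta,\qquad(1+A\bar A)\eta=\tau,\qquad\bar\psi=2i\sum_j\tau_j\eta_j .
\end{equation}
For an admissible configuration, $\tau\in\ell^2$, and \eqref{sep} gives $|A_{jk}|\le Ce^{-(E_j+E_k)/4}$. So $A$ is Hilbert--Schmidt. The same bounds hold for all $(x,t)$-derivatives, locally uniformly.

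We claim that $1+A\bar A$ is injective, and hence invertible. Let $\eta$ be in its kernel and put $\xi=-A\bar\eta$, so that $\eta=A\bar\xi$. By residues,
\[
\int_\R\Big|\sum_j\frac{\tau_j\eta_j}{z-w_j}\Big|^2dz=\pi i\sum_{j,k}(\sigma_j+\sigma_k)\eta_jA_{jk}\bar\eta_k=-2\re\Big(\pi i\sum_j\sigma_j\xi_j\eta_j\Big).
\]
With $\xi$ in place of $\eta$ the integral has the opposite value, so both integrals vanish. The series therefore vanishes near infinity. When ordered by $E_j$ its coefficients decay exponentially, and (B) gives $\eta=0$.

Thus \eqref{lin} defines $\psi$. Both convergence statements follow from the continuity of operator inversion, since the tails of $\tau$ and $A$ are uniformly small.

The translation rule is immediate. For the flip, take a finite configuration and multiply $Y$ on the right by ${\rm diag}(b,1/b)$, where $b=(z-w_k)/(z-\bar w_k)$; this is a standard device \cite{KMM}. It preserves $\psi$, replaces $(w_k,\alpha_k)$ by $(\bar w_k,4(\im w_k)^2/\bar\alpha_k)$, and multiplies the other $\alpha_j$ by $b(w_j)^2$. This is \eqref{flip}. In particular every finite configuration gives a multi-soliton. Flips and translations preserve admissibility, so we may pass to the limit. $\square$

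By \eqref{train} and \eqref{flip}, the train seen from $(x,t)$, with signs $\sigma$, has
\begin{equation}\label{zeta}
\zeta_j=\log\frac{2\im z_j}{c_j}-2i\big(z_j(x-m_j\ell)+z_j^2t\big)+2\sum_{k\ne j}\big(1_{\sigma_k=-1}-1_{m_k>m_j}\big)\Lambda(z_j,z_k).
\end{equation}
We allow the countably many sign sequences for which, with finitely many exceptions, $\sigma_k=-1$ exactly when $m_k>0$. Then the sum is finite and does not depend on $K$ for large $K$.

Put $\gamma(z,s)=\gamma_{\rho(\cdot,s)}(z)$, which is at least $c$ on a neighborhood of $\D$, and
\[
P(z,s)=\int_0^s\rho(z,s')\,ds',\qquad\Gamma(z,s)=\int_0^s\gamma(z,s')\,ds'.
\]
Fix $L,x,t$ and $\sigma$. By the Borel--Cantelli lemma, $|z_j-z_k|\ge(|m_j|+|m_k|)^{-2}$ for all but finitely many pairs. Together with Bernstein's inequality it also gives $E_j=2L|\Gamma(z_j,m_j\ell/L)|+\mathcal O(|m_j|^{2/3})\ge c|m_j|$ for large $|m_j|$. So the train is almost surely admissible, and $\psi$ exists.

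\head{Ground states.}
Assign to the flip of $k$ the cost $E_k$. By \eqref{flip}, flipping the elements of $I$ in any order costs $\E(I)$, and flipping back refunds the cost. So $\E$ is the increment of an energy on sign sequences, and the ground states are its minimizers. They select the dominant term of the tau function, as in \cite{LL}; see also \cite{Doyon}. The next estimate is Onsager's inequality \cite{Ons}.

\head{Lemma 2.} {\it If $r_j\geq0$ and $G(z_j,z_k)\le r_j+r_k$ for distinct $j,k\in I$, then $\E(I)\ge\sum_{j\in I}(E_j-7r_j-C)$.}

\noindent{\it Proof.} Let $z_{j'}$ be a nearest neighbor of $z_j$ within $I$. Spread the charge $\sigma_j$ uniformly on the circle about $z_j$ of radius $\epsilon_j=\frac12\min(|z_j-z_{j'}|,\im z_j)$. This leaves the mutual energies unchanged, and the total Green energy is nonnegative. Hence the double sum in \eqref{energy} is at least $-\sum_j\log(2\im z_j/\epsilon_j)\ge-\sum_j(C+r_j+r_{j'})$. A point of the plane is the nearest neighbor of at most six others. $\square$

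Under \eqref{sep} we obtain
\begin{equation}\label{ons}
\E(I)\ge\sum_{j\in I}\big(E_j-7\sqrt{|E_j|}-4M-C\big).
\end{equation}
The process $\Pi_f$ is almost surely admissible, because the expected number of pairs violating \eqref{sep} is at most $Ce^{-2M}$. Choose $M$ so that this is less than one, and then $u$ so that the summands in \eqref{ons} are positive for $E_j>u$. With positive probability the points with $E_j>u$ satisfy \eqref{sep} and, independently, there are no other points. So $\Pi_f$ is a ground state with positive probability, and $\nu_f$ is well defined.

The next lemma compares the ground state with an approximate one.

\head{Lemma 3.} {\it Let $H_j$ be real numbers and $N_j=L+|H_j|$. Suppose that a configuration has signs $\sigma^*_j=\sgn H_j$, that its real parts $h_j^*=\re\zeta_j$ and its eigenvalues satisfy
\begin{equation}\label{hyp}
|h^*_j-H_j|\le N_j^{0.501},\qquad|z_j-z_k|\ge\max(N_j,N_k)^{-2},\qquad\#\{j:|H_j|\le u\}\le Cu\quad(u\ge\sqrt L),
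\end{equation}
and that $L$ is large. Then a ground state is reached by finitely many flips. In every such ground state $|h_j-H_j|\le N_j^{0.502}$ for all $j$, and $\sigma_j=\sigma_j^*$ unless $|H_j|\le2L^{0.502}$.}

\noindent{\it Proof.} Lemma 2 with $r_j=C+2\log N_j$ gives $\E(I)\ge\sum_I(|H_j|/2-CL^{0.501})$. Thus only finitely many $I$ have $\E(I)\le0$, and a minimizer $I$ exists. At least half of its elements have $|H_j|\le4CL^{0.501}$. Therefore $|I|=\mathcal O(L^{0.501})$, and $N_k\le L^2$ on $I$. By \eqref{flip}, $|h_j-h_j^*|\le C|I|\log N_j$, which gives the bound on $h_j$. The last claim follows from $\sigma_jh_j\ge0$. $\square$

We now give the criterion for convergence to $\nu_f$. Let $\delta$ be a dyadic number comparable to $L^{-0.001}$. The letters $Q,Q'$ denote squares of the dyadic grid of mesh $\delta$, and $V(Q)=\int_QV$.

\head{Lemma 4.} {\it For each $L$ let $\Pt$ be a law on admissible configurations, and let $\A$ be a finite set of indices. Assume the following as $L\to\infty$.
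\begin{itemize}
\item[(a)] The point process $(z_j,\zeta_j)_{j\in\A}$ converges in law to $\Pi_f$, and $E_j\ge-o(1)$ on $\A$.
\item[(b)] The $z_j$, $j\in\A$, are at mutual distance at least $cL^{-0.505}$. For all unit intervals $J,J'$, the expected number of $j\in\A$ with $(z_j,E_j)\in Q\times J$ is at most $C\delta^2$. The expected number of pairs of distinct such points in $(Q\times J)\times(Q'\times J')$ is at most $C\delta^4$.
\item[(c)] With probability tending to one, $E_k\geq0$ for $k\notin\A$, $\sum_{k\notin\A}(2+E_k)^{-2}=o(1)$, and \eqref{sep} holds with $M=0$ whenever $k\notin\A$.
\end{itemize}
Let $\mathcal G$ be an event that implies the ground state property, and that holds whenever $\E(I)>0$ for all $I\ne\emptyset$. Then the law of the field under $\Pt(\cdot\,|\,\mathcal G)$ converges to $\nu_f$.}

\noindent{\it Proof.} Suppose that $j,k\in\A$ and $G(z_j,z_k)>r$. Then $cL^{-0.505}\le|z_j-z_k|\le Ce^{-r}$, so $\delta\le Ce^{-r/505}$. Given the square of $z_j$, the squares that can contain $z_k$ thus have total area at most $Ce^{-r/300}$. By (b), the expected number of pairs in $\A$ violating \eqref{sep} is at most
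\[
C\sum_{u,u'\ge0}e^{-(M+\sqrt u+\sqrt{u'})/300}\le Ce^{-M/300}.
\]
Also $\sum_\A(2+E_j)^{-2}$ has bounded expectation. So outside an event of vanishing probability the configuration is $M$-tame with a tight random $M$. By Skorokhod's theorem we may assume, along subsequences, that the configurations converge almost surely to $\Pi_f$ with $M$ bounded. The fields then converge by Lemma 1.

For an $M$-tame configuration, the sum of the negative terms in \eqref{ons} is bounded in terms of $M$. Hence $\E(I)>0$ as soon as $I$ contains an index with $E_j$ above a threshold depending only on $M$. Only boundedly many sets $I$ remain, and for $\Pi_f$ almost surely $\E(I)\ne0$ for all $I\neq\emptyset$. So $1_{\mathcal G}$ converges to the indicator that $\Pi_f$ is a ground state, an event of positive probability. $\square$

\head{The macroscopic problem.}
We solve \eqref{kin} in integrated form, in the spirit of \cite{DSY}. Define $F$ on $\D\times\R$ by $F(z,\Gamma(z,s))=P(z,s)$. Its derivative in the second variable is $\rho/\gamma$, which is nonnegative, bounded and uniformly continuous. Consider the equation
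\begin{equation}\label{U}
U+G\big[F(\cdot,U(\cdot))\big]=X\im z+T\im z^2 .
\end{equation}
The left side is a $C^1$ map of $C(\D)$, with derivative $1+Gq$, where $q$ is a multiplier with $0\le q\le C$. The operator $G$ is positive on $L^2(\D)$ and bounded from $L^2(\D)$ to $C(\D)$. Therefore
\[
(1+Gq)^{-1}=1-G\sqrt q\,(1+\sqrt q\,G\sqrt q)^{-1}\sqrt q
\]
is uniformly bounded on $C(\D)$. The same formula shows that \eqref{kin} defines $\gamma_fv_f$ uniquely. By Hadamard's global inverse function theorem, \eqref{U} has a unique solution, which is $C^1$ in $(X,T)$. The equation itself extends $U$ to a $C^1$ function of $z\in\overline{\C^+}$.

Define $S(z)$ near $\D$ by $\Gamma(z,S(z))=U(z)$. It is the macroscopic starting point of the solitons with eigenvalue $z$ that reach $(X,T)$. Put
\[
V(z)=\frac{\rho(z,S(z))}{2\gamma(z,S(z))},\qquad f=2V\partial_XU=\partial_X[F(z,U)].
\]
Differentiating \eqref{U} in $X$ gives $\partial_XU=\gamma_f$. So $\Delta\gamma_f=4\pi V\gamma_f$ in $\C^+$, with $\gamma_f=0$ on $\R$ and $\gamma_f=\im z+o(1)$ at infinity. The maximum principle gives $\gamma_f>0$. Thus $f$ is subcritical and $V=f/(2\gamma_f)$.

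Differentiating in $T$ gives $\partial_TU=-\gamma_fv_f$. Hence $\partial_T[F(z,U)]=-v_ff$, and $f$ is a weak solution of \eqref{kin}. At $T=0$ we have $U=\Gamma(\cdot,X)$ and $f=\rho(\cdot,X)$. If $\rho$ does not depend on $s$, then $S=X-v_\rho T$ and $f=\rho$. So Theorem 1 is the case $L=|t|$, $X=0$, $T=\pm1$ of Theorem 2.

Let $W(z,s)=U(z)-\Gamma(z,s)$. The next lemma says that solitons with nearby eigenvalues always drift apart. Its proof follows a classical argument for planar elliptic equations \cite{Ale}.

\head{Lemma 5.} {\it If $T\ne0$, then $a(z):=4(\partial_zW)(z,S(z))$ does not vanish on $\D$. In particular $\nabla v_f\ne0$ on $\D$ for every subcritical $f$.}

\noindent{\it Proof.} Fix $s$ and write $W=W(\cdot,s)$, so that
\begin{equation}\label{W}
W=(X-s)\im z+T\im z^2-G\big[F(\cdot,U)-F(\cdot,\Gamma(\cdot,s))\big].
\end{equation}
Since $F$ is monotone and Lipschitz, $\Delta W=qW$ with $0\le q\le C$. Also $W=0$ on $\R$. By the maximum principle, every component of $\{W>0\}$ or $\{W<0\}$ in $\C^+$ is unbounded. At infinity $W/\im z=X-s+2T\re z+\mathcal O(|z|^{-2})$, and this expansion can be differentiated. So each of the two sets is connected outside a large square, and therefore connected.

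Suppose that $W$ and $\nabla W$ vanish at $z_0\in\C^+$. By the Hartman--Wintner theorem \cite{HW}, a nonzero solution of $|\Delta W|\le C|W|$ has at such a point the form $\re(b(z-z_0)^k)+o(|z-z_0|^k)$, with $b\ne0$ and $k\ge2$. So $W$ has alternating signs on four short rays from $z_0$. Joining the two positive rays inside $\{W>0\}$ gives a Jordan curve that separates the two negative rays, a contradiction. For the last claim take $\rho=f$, for which $W=\gamma_f(X-v_fT-s)$. $\square$

\head{Random soliton gas: proof of Theorem 2.}
We observe the train from $(x,t)=(LX,LT)$ with $T\ne0$. We write w.h.p.\ for ``with probability tending to one''. Put
\[
H(z,m)=2L\,W(z,m\ell/L),\qquad H_j=H(z_j,m_j),\qquad R=L^{0.503},\qquad\lambda=L^{-0.52},\qquad\lambda'=L^{-0.995}.
\]
Then $N_j=L+|H_j|$ is comparable to $L+|m_j|$. Call $j$ {\it near} if $|H_j|\le2R$. We will resample near eigenvalues in $\lambda\times\lambda'$ rectangles. These are small enough for the solitons to decouple, since $R\lambda\ll1$. They are long enough to move $h_j$ by $L\lambda=L^{0.48}$, a scale on which we can count solitons. They are wide enough to randomize the phases, since $L\lambda'\gg1$.

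By Lemma 5 there is a fixed dyadic grid, the {\it coarse grid}, with a direction $e\in\{1,i\}$ for each square such that $|\re(a(z)e)|\ge c$ on the part of $\D$ in that square. Let $e_j$ be the direction at $z_j$.

\smallskip\noindent{\it Step 1: the ground state.}
For $z\in\D$, consecutive values of $H(z,\cdot)$ decrease by $2\ell\gamma+\mathcal O(1/L)$. Hence, for a Borel set $B$ and an interval $J$,
\begin{equation}\label{mean}
\mathbb E\,\#\{j:z_j\in B,\ H_j\in J\}\le C|B|(|J|+1),
\end{equation}
and this expectation equals $|J|V(B)+\mathcal O(|B|R^2/L)$ when $J\subset[-2R,2R]$.

We check that \eqref{hyp} holds w.h.p. The third condition follows from \eqref{mean} and Bernstein's inequality. The second fails with probability $\mathcal O(L^{-2})$, because $p$ is bounded. For the first, take the real part of \eqref{zeta}, with $\sigma^*_k=-1$ exactly when $m_k\ell>LS(z_k)$, and condition on the pulse of $j$. The sum involves $\mathcal O(N_j)$ independent pulses. By the second condition we may truncate $G$ at $C\log N_j$. Up to $\mathcal O(\log N_j)$, the mean of the last term in \eqref{zeta} then has real part
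\[
2L\,G\big[P(\cdot,m_j\ell/L)-P(\cdot,S(\cdot))\big](z_j).
\]
By \eqref{W}, $h_j^*$ has mean $H_j+\mathcal O(\log N_j)$. Bernstein's inequality and a union bound over $j$ give the first condition.

So Lemma 3 applies. From now on $\sigma$ denotes the signs of the ground state, with ties broken by a fixed enumeration, and $\zeta_j,h_j,E_j$ refer to it. For near $j$, only indices with $|m_k|\le C_0L$ contribute to \eqref{zeta}, where $C_0$ is a constant.

\smallskip\noindent{\it Step 2: geometry of the spectrum.} The following hold w.h.p.
\begin{itemize}
\item[(i)] Every disk of radius $r$ contains at most $C(Lr^2+\log L)$ eigenvalues with $|m_k|\le C_0L$, and at most $C(Rr^2+\log L)$ near ones.
\item[(ii)] Near eigenvalues are at mutual distance at least $L^{-0.505}$.
\item[(iii)] If $j$ is near, no other eigenvalue with $|m_k|\le C_0L$ lies within $2L^{-0.99}$ of the segment $z_j+e_j[-\lambda,\lambda]$.
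\item[(iv)] If $j$ is near, then $z_j$ is farther than $2\lambda$ from $\partial\D$ and from the lines of the coarse grid, and the value of $p$ at its pulse is at least $L^{-0.51}$.
\end{itemize}
Indeed, (i) is Chernoff's bound on a polynomial family of disks. By \eqref{mean} and the boundedness of $p$, the other three fail with probabilities $\mathcal O(R^2L^{-1.01})$, $\mathcal O(RL\lambda L^{-0.99})$ and $\mathcal O(RL^{-0.51})$, all of which tend to zero.

\smallskip\noindent{\it Step 3: counting below the scale $\sqrt L$.}
We claim that w.h.p., for all $Q$ and all intervals $J\subset[-\sqrt L,\sqrt L]$,
\begin{equation}\label{count}
\#\{j\text{ near}:z_j\in Q,\ h_j\in J\}=|J|V(Q)+\mathcal O(\delta^2L^{0.46}),
\end{equation}
and that the upper bound holds for every interval $J$.

Divide $Q$ into squares $B$ of side $\kappa\asymp L^{-0.1}$. Let $j,j'$ be near, with eigenvalues in the same $B$. Then $|m_j-m_{j'}|\le C\kappa L$. Conditionally on their pulses, $h^*_j-h^*_{j'}$ has variance $\mathcal O(\kappa L+\kappa^2L\log L)=\mathcal O(L^{0.9})$. As in Step 1, w.h.p.\ it is within $L^{0.455}$ of $H_j-H_{j'}$ for all such pairs. The flips from $\sigma^*$ to $\sigma$ concern only near indices. By (i) and (ii), they change this difference by at most $C(R\kappa+R\kappa^2\log L)\le L^{0.41}$.

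So on each $B$ the difference $h_j-H_j$ equals a random constant, of size $o(R)$, up to an error $L^{0.46}$. By Step 1 and Bernstein's inequality, w.h.p.
\[
\#\{j:z_j\in B,\ H_j\in J\}=|J|V(B)+\mathcal O(\kappa^2L^{0.46})
\]
simultaneously for all $B$ and all $J\subset[-2R,2R]$. The random constant therefore does not matter, and summing over $B$ proves \eqref{count}.

\smallskip\noindent{\it Step 4: resampling.}
Let $\mathcal R=[-\lambda/2,\lambda/2]+i[-\lambda'/2,\lambda'/2]$. Given the eigenvalues, choose independent points $q_j$ uniformly in $z_j+e_j\mathcal R$. Define the cells $\mathcal C_j=q_j+e_j\mathcal R$ and the {\it active} set
\[
\A=\{j:|H(q_j,m_j)|\le R\}.
\]
Active indices are near, and the others have $|H_j|\ge R/2$. Let $\F$ be generated by all the $q_j$, the coarse squares of all the $z_j$, and the eigenvalues $z_k$ with $k\notin\A$.

Fix a sample with the properties found so far, and draw $(z'_j)_{j\in\A}$ from the conditional law of the active eigenvalues given $\F$. Primes denote quantities computed from these new eigenvalues, with the same signs $\sigma$. Different pulses are independent. By (iv), within a pulse the density is $1+o(1)$ times the uniform density on the product of the cells. Conditioning also on $\sigma$ amounts to conditioning on the event $\mathcal G$ that the new eigenvalues select the same ground state.

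Let $\varphi_j(z)$ be the right side of \eqref{zeta} with $z_j$ replaced by $z$, where the first term and all other eigenvalues keep their sampled values. By (i) and (ii),
\begin{equation}\label{dec}
|\zeta_j'-\varphi_j(z_j')|\le C\lambda\Big(1+\sum_{k\in\A\setminus\{j\}}\frac1{|z_j-z_k|}\Big)\le C\lambda\big(R+L^{0.505}\log L\big)\le L^{-0.01}.
\end{equation}
By (iii), $\varphi_j$ is holomorphic on $\mathcal C_j$. Moreover, w.h.p.,
\begin{equation}\label{der}
\frac{d\varphi_j}{dz}=L\big(a(z_j)+o(1)\big)\quad\text{on }\mathcal C_j,\ \text{uniformly in }j\in\A .
\end{equation}
To see this, split the kernel $\partial_z\Lambda$ smoothly at distance $r$ from its singularity. By (i) and (iii), the singular part contributes $\mathcal O(rL+L^{0.99}\log L)$. In the regular part we may replace $\sigma$ by $\sigma^*$ at a cost $\mathcal O(R/r)$. The law of large numbers then applies, uniformly in $(z,m_j/L)$ by equicontinuity. Letting $r\to0$ slowly gives $2\partial_zH(z,m_j)+o(L)$, which is \eqref{der}.

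On $\mathcal G$ all $E'_j$ are nonnegative. By \eqref{dec}, $\mathcal G$ is therefore contained in the product event
\[
z_j'\in\mathcal C_j^+:=\{z\in\mathcal C_j:\sigma_j\re\varphi_j(z)\ge-L^{-0.01}\}\quad\text{for all }j\in\A .
\]
Let $\Pt$ be the law of the resampled configuration conditioned on this product event. Under $\Pt$ the pulses are still independent, with densities $1+o(1)$ times uniform on the products of the $\mathcal C_j^+$. The law of the configuration given $(\F,\sigma)$ is exactly $\Pt(\cdot\,|\,\mathcal G)$. It remains to check the hypotheses of Lemma 4.

\smallskip\noindent{\it Step 5: the intensity.}
Put $d_j=L^{0.48}|\re(a(z_j)e_j)|$. Consider the long segment of $\mathcal C_j$ through $z_j$. Let $\omega_j$ be the fraction of it that lies on the side of $z_j$ where $\sigma_j\re\varphi_j$ increases. Given the eigenvalues, these fractions are independent and uniform on $[0,1]$; note that every $j$ with $E_j\le\sqrt L$ is active, whatever $q_j$ is. By \eqref{der}, along this segment $\sigma_j\re\varphi_j$ increases from
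\[
E_j^-=E_j-(1-\omega_j)d_j(1+o(1))\qquad\text{to}\qquad E_j^+=E_j+\omega_jd_j(1+o(1)).
\]
On the parallel segments these values change by $\mathcal O(L^{0.005})$. Define
\[
\mu_j=\frac1{E_j+\omega_jd_j}\quad\text{if }L^{0.01}\le E_j+\omega_jd_j\le d_j,\qquad\mu_j=0\quad\text{otherwise}.
\]
We need three more properties of the sample, each valid w.h.p.

First, no $j$ has $E_j+\omega_jd_j<L^{0.01}$. Indeed, by \eqref{count} there are $\mathcal O(L^{0.46})$ candidates, each with probability $\mathcal O(L^{-0.47})$.

Second, given a deterministic sequence $\epsilon_L\to0$, only $o(L^{0.48})$ indices have $|E_j-(1-\omega_j)d_j|\le\epsilon_Ld_j$. This follows from \eqref{count} and Markov's inequality. Call these indices {\it marginal}. We let $\epsilon_L$ decay so slowly that $\epsilon_Ld_j$ dominates $L^{0.01}$ and the errors above.

Third, for all $Q$ and each choice of sign,
\begin{equation}\label{int}
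\sum_{j:\ z_j\in Q,\ \sigma_j=\pm1}\mu_j=V(Q)+o(\delta^2).
\end{equation}
Indeed, the mean of $\mu_j$ over $\omega_j$ is $d_j^{-1}\log_+\big(d_j/\max(E_j,L^{0.01})\big)$. As a function of $E_j\ge0$ this is decreasing, is $\mathcal O(L^{-0.48}\log L)$, and has integral $1+o(1)$. On $Q$ the number $d_j$ is constant up to a factor $1+o(1)$. So \eqref{count} and summation by parts give \eqref{int} in mean. Since $\mu_j\le L^{-0.01}$, the variance is $\mathcal O(L^{-0.01}\delta^2)$. A deviation $\delta^3$ in any one of the $\mathcal O(\delta^{-2})$ squares thus has probability $\mathcal O(L^{-0.01}\delta^{-6})\to0$.

\smallskip\noindent{\it Step 6: conclusion.}
Slice $\mathcal C_j^+$ into long segments. This shows that under $\Pt$ the variable $\sigma_j\re\varphi_j(z_j')$ has density at most $C(\mu_j+L^{-0.48})$, and stays within $CL^{0.48}$ of $E_j$. For two distinct indices the joint density is bounded by a constant times the product of these bounds. Together with \eqref{count}, \eqref{dec}, \eqref{int} and (ii), this proves (b).

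For (a), fix a bounded range of values of $\sigma_j\re\zeta\geq0$. The marginal indices contribute $o(1)$ to the intensity there. Any other index that can reach this range has $\mu_j>0$ and $E_j^-\le-L^{0.01}$. For such an index, write $a=a(z_j)$ and $b=|\re(ae_j)|$. By \eqref{der}, $\varphi_j$ is injective on the convex set $\mathcal C_j$, and up to factors $1+o(1)$:
\begin{itemize}
\item its Jacobian is $L^2|a|^2$;
\item the area of $\mathcal C_j^+$ is $\lambda'/(\mu_jLb)$;
\item the image of $\mathcal C_j^+$ meets each vertical line of our range in a segment of length $L\lambda'|a|^2/b$.
\end{itemize}
This length tends to infinity. So $\varphi_j(z_j')$, taken modulo $2\pi i$, has density $(1+o(1))\mu_j/2\pi$ on our range. By \eqref{int} the total intensity converges to $V\,d^2z\,d^2\zeta/2\pi$. The pulses are independent, each contributes a point with probability $o(1)$, and the probability that some pulse contributes two is $\mathcal O(L^{-0.01})$. The Poisson limit theorem and \eqref{dec} give (a).

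For (c), Lemma 3 gives $E_k\ge|H_k|/2$ for $k\notin\A$, and $N_k\le H_k^2$ for these $k$. Each $z'_j$ has density at most $CL^2$. Hence, outside an event of probability $\mathcal O(RL^2\sum_kN_k^{-8})=o(1)$, we have $|z_j'-z_k|\ge N_k^{-4}$ for all $j\in\A$ and $k\notin\A$. By (ii), at most one cell lies within $L^{-0.505}/3$ of $z_k$. So
\[
|E'_k-E_k|\le C\log N_k+CR\lambda L^{0.505}=o(|H_k|).
\]
Thus $E'_k\ge|H_k|/3$, while $G$ is at most $C\log\max(N_j,N_k)$ on every pair. With \eqref{hyp} this gives (c).

By Lemma 4, the law of the field given $(\F,\sigma)$ converges to $\nu_f$ along every sequence of samples with the above properties. These samples have probability tending to one. Theorems 1 and 2 follow. $\square$

\head{Mixing and absence of shielding: proof of Theorem 3.}
Let $\psi$ now be the field of the unconditioned process $\Pi_f$. We show that for every event $\mathcal B$ and every bounded continuous functional $\Phi$,
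\begin{equation}\label{mix}
\mathbb E\big[1_{\mathcal B}\,\Phi(\psi(x+\cdot\,,t+\cdot))\big]\longrightarrow\mathbb P(\mathcal B)\,\nu_f(\Phi)\qquad\text{as }L:=|x|+|t|\to\infty .
\end{equation}
Comparing $(x,t)$ with a fixed translate of it then gives the invariance of $\nu_f$. Taking $\mathcal B$ inside the ground state event gives mixing. It suffices to prove \eqref{mix} when $\mathcal B$ depends only on the points with $|h_j|\le u$, for a fixed $u$. Here $h_j$ refers to the untranslated process.

Put $g=2\gamma_f(x-v_ft)$ and $H_j=h_j+g(z_j)$. Move the origin to $(x,t)$ and flip to the signs $\sgn H_j$. This adds to $h_j$ the quantity
\[
2x\im z_j+2t\im z_j^2+2\sum_{k\ne j}(1_{H_k<0}-1_{h_k<0})G(z_j,z_k).
\]
The last term has mean $-2G(Vg)(z_j)$, so by \eqref{kin} the whole quantity has mean $g(z_j)$. The Mecke formula and Bernstein's inequality give \eqref{hyp} w.h.p., as in Step 1. Let $\sigma$ be the signs of the ground state of the translated configuration.

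Take $\A=\{j:|H_j|\le R,\ |h_j|>u\}$. Let $\F$ be generated by the points outside $\A$ and by $(z_j,\sgn h_j)$ for $j\in\A$. Then $\mathcal B\in\F$. Given $\F$, the active phases and the active $H_j$ are independent and uniform, the latter on intervals. For fixed $\sigma$, each translated $\zeta_j$ differs from the original one by an $\F$-measurable constant. Let $\Pt$ be this law conditioned on all translated $E_j$, $j\in\A$, being nonnegative. As before, the law given $(\F,\sigma)$ is $\Pt(\cdot\,|\,\mathcal G)$.

By Lemma 5 the set $Z=\{z\in\D:|g(z)|\le2R\}$ has area $\mathcal O(R/L)$. So w.h.p.\ at most $L^{0.01}$ active points lie over $Z$, and no point over $Z$ has $|h_j|\le L^{0.1}$. In particular $|H_k|>R$ outside $\A$, and (c) follows from Lemma 3.

For an active point over $Z$, the interval allowed by $\Pt$ contains the sampled value. If one of its ends is at $|h|=u$, its length is at least $L^{0.1}-u$. Otherwise its length is at least $R/2$. So these points contribute a total density $\mathcal O(L^{-0.09})=o(\delta^2)$.

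For the other active points, Lemma 3 shows that $E_j$ is uniform on $[0,R(1+o(1))]$. It also shows that w.h.p.\ each $Q$ contains $RV(Q)+o(R\delta^2)$ of them of each sign. The separation (ii) holds w.h.p.\ as well. This gives (a) and (b), and Lemma 4 proves \eqref{mix}.

It remains to recover $f$ from one sample. For a finite configuration, the coefficients of the expansion of $Y{\rm diag}(1,-1)Y^{-1}$ at $z=\infty$ are universal polynomials in $\psi$, $\bar\psi$ and their $x$-derivatives \cite{FT}. The $(2,1)$ entry of this matrix is $2Y_{21}Y_{22}$. Since $(\xi_j,\eta_j)^T=\tau_jY_2(w_j)$, a computation of residues gives
\begin{equation}\label{wolff}
Y_{21}Y_{22}=\sum_j\Big(\frac{\eta_j^2}{z-w_j}-\frac{\bar\xi_j^{\,2}}{z-\bar w_j}\Big).
\end{equation}
Passing to the limit as in Lemma 1, the field of $\Pi_f$ determines this series for large $|z|$, at $x=t=0$.

Put $n_j=|\xi_j|^2+|\eta_j|^2$. The next bounds hold uniformly over large truncations, with constants depending on the sample. From \eqref{sep} and \eqref{lin} we get $n_j\le Ce^{-E_j+2\sqrt{E_j}}$. Expanding $\det Y=1$ at $w_j$ gives
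\[
1=\det(Y_1^{\rm reg},Y_2)(w_j)+\tau_j^2\det(Y_2,\partial_zY_2)(w_j),
\]
where $Y_1^{\rm reg}$ is $Y_1$ without its pole at $w_j$. By \eqref{sep}, both $Y_1^{\rm reg}(w_j)$ and $\partial_zY_2(w_j)$ are $\mathcal O(e^{2\sqrt{E_j}})$. So $|Y_2(w_j)|\ge ce^{-2\sqrt{E_j}}$, and altogether
\[
-\log n_j=E_j+\mathcal O\big(1+\sqrt{E_j}\big).
\]
The coefficients in \eqref{wolff} thus decay exponentially. Applying (B) to the difference of two such series shows that $\psi$ determines all the pairs $(z_j,n_j)$. By the law of large numbers, almost surely
\[
V(B)=\lim_{u\to\infty}\frac1{2u}\,\#\{j:z_j\in B,\ n_j\ge e^{-u}\}
\]
for every dyadic square $B$. This remains true after conditioning on the ground state event. Finally $V$ determines $\gamma_f=(1+2GV)^{-1}\im z$, and $f=2V\gamma_f$. $\square$

\head{Remark.} In \cite{BGO} the $N$ norming constants all have size $1/N$. Their Cauchy sum tends to an area integral, which does not determine its density. At equilibrium the residues decay exponentially, and (B) rules out such cancellations.

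\head{Conclusions.}
We have shown that random trains of FNLS multi-solitons relax, on the infinite line and at every density below condensation, to an explicit mixing state. This state is determined by the density of states and in turn determines it. For modulated trains the same states appear locally at every nonzero macroscopic time. Random phases and local equilibrium are consequences of the dynamics here, and neither is assumed initially.

The proof needs reflectionless data with spectrum away from the real axis, and it gives no rate of convergence. Data with radiation, such as Gaussian random waves, are not covered. Neither are condensates, for which $\gamma_f$ vanishes and the intensity $V$ is infinite.

\end{document}
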